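\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{janson}{Janson's inequality}
\newtheorem*{ingham}{Ingham's theorem}
\theoremstyle{definition}
\newtheorem*{defx}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ntt}{Notation}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathscr{A}}

\begin{document}

\title{The postage stamp problem up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $h,k\geq 2$, let $n(h,k)$ be the largest $n$ for which $k$ positive integers can be chosen so that each of $1,2,\ldots,n$ is a sum of at most $h$ of them. We show that, for an absolute constant $C$,
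\[ \frac{1}{\min\{h,k\}^{C}}\binom{h+k}{h} \leq n(h,k) < \binom{h+k}{h}. \]
Earlier constructions miss the upper bound by a factor exponential in $\min\{h,k\}$. In particular, the leading constants in Rohrbach's problem have exponential growth rate $e$, both for fixed $h$ and for fixed $k$, and $n(h,h)^{1/h}\to 4$.

For large $k$ we run the Erd\H{o}s--Tetali construction on a range so short that its logarithmic loss is polynomial in $h$, and then enlarge the resulting basis deterministically. For the other values of $k$ we use a random sequence of geometric growth.
\end{abstract}
\maketitle

\section{Introduction}
Write $\N=\{0,1,2,\ldots\}$. A finite set $\A$ of positive integers is an \emph{$h$-basis for $n$} if every integer in $[1,n]$ is a sum of at most $h$ elements of $\A$, with repetitions allowed. The \emph{extremal range} $n(h,k)$ is the largest $n$ having an $h$-basis with at most $k$ elements. The \emph{postage stamp problem} asks for the size of $n(h,k)$: there are $k$ denominations, and an envelope has room for $h$ stamps. Counting multisets gives
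\begin{equation}\label{count}
 n(h,k)+1\leq \binom{h+k}{h}.
\end{equation}
In the other direction, the sets $\{xb^i: 1\leq x<b,\ 0\leq i<h\}$ with $b=\lfloor k/h\rfloor+1$, and $\{b^i:0\leq i<k\}$ with $b=\lfloor h/k\rfloor+1$, show that
\begin{equation}\label{digits}
 n(h,k)+1> (k/h)^h \quad\text{and}\quad n(h,k)+1>(h/k)^k .
\end{equation}
When one parameter is much larger than the other, \eqref{count} and \eqref{digits} differ by a factor of roughly $e^{\min\{h,k\}}$.

The problem goes back to Rohrbach \cite{roh37} in 1937, and appears in the problem collections of St\"ohr \cite{stoh55}, Alter and Barnett \cite{altbar80} and Guy \cite[C12]{guy04}; see Nathanson \cite{nat26} for recent questions on finite $h$-bases. The improvements of \eqref{digits} that we know of start from a good basis with one parameter small and apply the product inequality
\[ n(h_1+h_2,k_1+k_2)+1\geq (n(h_1,k_1)+1)(n(h_2,k_2)+1) \]
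(cf.\ Mrose \cite{mro74,mro79}). For fixed $h$ and $k\to\infty$, Windecker's basis of order three \cite{win76} gains a factor $(4/3)^{\lfloor h/3\rfloor}$ in this way. For fixed $k$ and $h\to\infty$, Mrose gains a factor $2^{\lfloor k/4\rfloor}$. On the diagonal, Fibonacci numbers give $n(h,h)\gg (2.618)^h$ (cf.\ \cite{altbar80}), whereas \eqref{count} is close to $4^h$. Better small examples raise these growth rates a little, but leave an exponential gap. As for upper bounds, R{\o}dseth \cite{rod90} improved \eqref{count} for fixed $k$ by the factor $(1-1/k)^{k-1}+o(1)$, which is bounded away from zero.

We close the exponential gap for all values of the parameters.

\begin{mainthm}
There is an absolute constant $C$ such that, for all integers $h,k\geq 2$,
\[ n(h,k)\geq \frac{1}{\min\{h,k\}^{C}}\binom{h+k}{h}. \]
Furthermore, when $k\geq h^{50}$ the denominator may be replaced by $Ch^3\log h$.
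\end{mainthm}

Thus every limit point of $n(h,k)/(k/h)^h$ as $k\to\infty$ is $e^{h+O(\log h)}$, every limit point of $n(h,k)/(h/k)^k$ as $h\to\infty$ is $e^{k+O(\log k)}$, and $n(h,h)=4^{h+O(\log h)}$.

Our starting point is the method by which Erd\H{o}s and Tetali \cite{erdtet90} found bases of order $h$ with about $\log n$ representations of $n$. We use it in the form developed by T\'afula \cite{taf19}: prescribe the growth of a random sequence, compute expected numbers of representations, and prove concentration. Applied directly, the method loses a factor $\log n$, which for fixed $h$ is eventually worse than \eqref{digits}. However, it already works when $n=h^{O(h)}$, and there $\log n$ is only $O(h\log h)$. This leads to the following four steps.
\begin{enumerate}[I.]
 \item Define two random sequences: one with counting function of order $x^{1/(h-1)}$, for use when $k\geq h^{50}$, and one of geometric growth, for use when $k<h^{50}$.
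 \item Estimate the expected numbers of representations and of coincidences between sums, uniformly in the parameters.
 \item Show that with positive probability no integer in the relevant range is missed.
 \item When $k\geq h^{50}$, replace each element of the first sequence by a rounded arithmetic progression, at a cost that does not depend on $k$.
\end{enumerate}

Several other ideas are borrowed. Step IV is modeled on Davydov's concatenation of covering codes \cite{dav90}, which attaches independent subspaces to the elements of a small starting configuration; we use finite subgroups of $\R/\Z$ in place of subspaces. The count of coincidences in Step II is a discrete relative of the $L^2$ method for random iterated function systems \cite{pss06}. The use of random translates to pass from a partial covering to a full one comes from Rogers \cite{rog59} and Erd\H{o}s and R\'enyi \cite{erdren65}. In our setting there are no spare denominations to serve as translates, so the same random elements must do both jobs, at every scale.

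\begin{ntt}
All constants implied by $O$, $\ll$ and $\gg$ are absolute, and ``large'' means larger than a suitable absolute constant. Intervals are intervals of integers, and $S+S'=\{s+s':s\in S,\ s'\in S'\}$. We write $\Pr$ and $\E$ for probability and expectation.
\end{ntt}

\section{Preliminaries}

\subsection{Tools}
We quote two results.

\begin{janson}[Theorem 8.1.1 of Alon \& Spencer \cite{alon16}]
Let $\omega$ be a random subset of a finite set, with elements chosen independently, and let $\mathcal{R}$ be a family of subsets of that set. Put
\[ \mu=\sum_{R\in\mathcal{R}}\Pr(R\subseteq\omega),\qquad
\Delta=\sum_{\substack{(R,R')\in\mathcal{R}^2\\ R\neq R',\ R\cap R'\neq\varnothing}}\Pr(R\cup R'\subseteq\omega). \]
Then $\omega$ contains no member of $\mathcal{R}$ with probability at most $e^{-\mu+\Delta/2}$.
\end{janson}

\begin{ingham}[\cite{ing37}]
As $x\to\infty$, the number of primes in $(x,x+x^{2/3}]$ is asymptotic to $x^{2/3}/\log x$.
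\end{ingham}

\subsection{Binomial coefficients}
For $\alpha>0$ and $x\in\N$, let
\[ \gamma_\alpha(x):=\prod_{l=1}^{x}\Big(1+\frac{\alpha-1}{l}\Big) \]
be the coefficient of $z^x$ in $(1-z)^{-\alpha}$. The convolution of $\gamma_\alpha$ and $\gamma_{\alpha'}$ is $\gamma_{\alpha+\alpha'}$, and $\gamma_1\equiv 1$. From $1+t\leq e^t$ we get, for $0<\alpha\leq 1$ and integers $Y\geq 1$,
\begin{equation}\label{gamma}
 \gamma_\alpha(x)\leq (x+1)^{\alpha-1},\qquad \sum_{x\leq Y}\gamma_\alpha(x)=\gamma_{1+\alpha}(Y)\leq (eY)^{\alpha}.
\end{equation}

Next, for $\lambda>0$ put
\[ \beta=\beta(\lambda):=(1+\lambda)(1+1/\lambda)^{\lambda}. \]
Then $1+\lambda\leq\beta\leq e(1+\lambda)$, and the derivative of $\log\beta$ is $\log(1+1/\lambda)$. The number of $x\in\N^j$ with $x_1+\cdots+x_j\leq\lambda j$ is $\binom{s+j}{j}$, where $s=\lfloor\lambda j\rfloor$. For $j\geq 1$ we have
\begin{equation}\label{entropy}
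 \frac{\lambda}{4j(1+\lambda)}\,\beta^j\leq\binom{s+j}{j}\leq\beta^j .
\end{equation}
Indeed, consider a binomial variable with $s+j$ trials and success probability $1/(1+\lambda)$. Its mean is at most $j$, so it is less than $2j$ with probability at least $1/2$. A most likely value is $\lfloor (s+j+1)/(1+\lambda)\rfloor=j$. Hence
\[ \frac{1}{4j}\leq\binom{s+j}{j}(1+\lambda)^{-j}(1+1/\lambda)^{-s}\leq 1, \]
which gives \eqref{entropy}.

\section{Two spaces of sequences (Step I)}
The first space is a finite piece of the Erd\H{o}s--Tetali space. Its weights are chosen so that their convolutions are known exactly.

\begin{defx}[The space $\mathcal{S}_g$]
For a large integer $g$, put
\[ M:=22g\log g,\qquad \kappa:=(g!\,M)^{1/g}, \]
\[ y:=g^{5g},\qquad m_0:=g^{8g},\qquad m_1:=g^{10g}. \]
In $\mathcal{S}_g$, the random set $\omega\subseteq[y,m_1]$ contains each $x\in[y,m_1]$ independently with probability $\kappa\gamma_{1/g}(x)$.
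\end{defx}

Stirling's formula gives $g/e\leq\kappa\leq g/2$, so by \eqref{gamma} these probabilities are less than $1$. Also by \eqref{gamma}, the mean and variance of $|\omega|$ are at most $\kappa(em_1)^{1/g}$. Setting
\begin{equation}\label{defK}
 K:=(1+1/g)\,\kappa\,(em_1)^{1/g},
\end{equation}
we obtain from Chebyshev's inequality that
\begin{equation}\label{size}
 \Pr(|\omega|>K)\leq 1/4.
\end{equation}
For later use, note that
\begin{equation}\label{Kbounds}
 K\leq g^{11},\qquad 2\,g!\,m_1\leq K^g\leq e^2\,g!\,Mm_1 .
\end{equation}

In the second space, $\lambda$ stands for the average number of times a denomination may be used.

\begin{defx}[The space $\mathcal{G}_{\lambda,k}$]
Let $k$ be a large integer, let $\lambda\geq k^{-99/100}$ be real, and write $\beta=\beta(\lambda)$ and $A_i:=\lceil\beta^{i-1}\rceil$. In $\mathcal{G}_{\lambda,k}$, the integers $a_1,\ldots,a_k$ are independent, with $a_i$ uniform on $[A_i,2A_i-1]$.
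\end{defx}

The $a_i$ need not be distinct or increasing. We always have $a_1=1$ and
\begin{equation}\label{asize}
 \beta^{i-1}\leq a_i<4\beta^{i-1}.
\end{equation}

\section{The fundamental lemmas (Step II)}
Let $\mathcal{R}(n)$ be the family of $g$-element subsets of $[y,m_1]$ with sum $n$, and let $\mu(n)$ and $\Delta(n)$ be the corresponding quantities in Janson's inequality.

\begin{lem}[Fundamental lemma, representations]\label{fund1}
In $\mathcal{S}_g$, for every $n\in[m_0,m_1]$,
\[ M/2\leq\mu(n)\leq M\quad\text{and}\quad\Delta(n)\leq 1. \]
\end{lem}
\begin{proof}
Give each $(x_1,\ldots,x_g)\in\N^g$ with sum $n$ the weight $\prod_i\gamma_{1/g}(x_i)$. The total weight is $\gamma_1(n)=1$. Since $\kappa^g/g!=M$, the ratio $\mu(n)/M$ is the weight of the tuples whose entries are distinct and at least $y$. By \eqref{gamma}, the tuples with an entry below $y$ have weight at most
\[ g\sum_{x<y}\gamma_{1/g}(x)\gamma_{1-1/g}(n-x)\leq g\Big(\frac{ey}{n-y}\Big)^{1/g}\leq 2g^{-2}. \]
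Those with a repeated entry $x\geq y$ have weight at most
\[ g^2\sum_{y\leq x\leq n/2}\gamma_{1/g}(x)^2\gamma_{1-2/g}(n-2x)\leq g^2\sum_{x\geq y}(x+1)^{-3/2}\leq 2g^2y^{-1/2}. \]
This proves the estimate for $\mu(n)$.

Now fix $R\in\mathcal{R}(n)$ and a subset $I\subseteq R$ of size $\ell$, where $1\leq\ell\leq g-1$. If $R'\in\mathcal{R}(n)$ and $R\cap R'=I$, then $R'\setminus I$ is a set of $g-\ell$ elements whose sum $n'\geq y$ is determined by $I$. Therefore
\[ \sum_{R':\,R\cap R'=I}\Pr(R'\setminus I\subseteq\omega)\leq\frac{\kappa^{g-\ell}}{(g-\ell)!}\gamma_{1-\ell/g}(n')\leq M\Big(\frac{g}{\kappa}\Big)^{\ell}y^{-\ell/g}\leq M(eg^{-5})^{\ell}. \]
There are at most $g^\ell$ choices of $I$. It follows that
\[ \Delta(n)\leq\mu(n)\,M\sum_{\ell\geq1}(eg^{-4})^\ell\ll M^2g^{-4}, \]
which tends to $0$ as $g\to\infty$.
\end{proof}

In $\mathcal{G}_{\lambda,k}$ we only need to know that there are many different sums. For $1\leq j\leq k$, let
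\[ \Sigma_j:=\Big\{\sum_{i\leq j}x_ia_i:\ x\in\N^j,\ \sum_{i\leq j}x_i\leq\lambda j\Big\}. \]

\begin{lem}[Fundamental lemma, distinct sums]\label{fund2}
In $\mathcal{G}_{\lambda,k}$, for every $1\leq j\leq k$,
\[ \E\big(|\Sigma_j|^{-1}\big)\ll k^5\beta^{-j}. \]
\end{lem}
\begin{proof}
Let $\mathcal{X}$ be the set of $x\in\N^j$ with $x_1+\cdots+x_i\leq\lambda i$ for \emph{every} $i\leq j$. Any $x\in\N^j$ with total $s\leq\lambda j$ has a cyclic shift in $\mathcal{X}$: as in the cycle lemma \cite{dvomot47}, start just after an index maximizing $\sum_{l\leq i}(x_l-s/j)$. Hence \eqref{entropy} and $\lambda\geq 1/k$ give
\[ |\mathcal{X}|\geq\beta^j/(8k^3). \]

Let $Z$ be the number of pairs $(x,x')\in\mathcal{X}^2$ with $\sum x_la_l=\sum x'_la_l$. Suppose that such a pair has $x\neq x'$, and let $i$ be the last index at which they differ. By \eqref{asize}, both sums over $l<i$ lie between $0$ and $4\lambda k\beta^{i-2}\leq 4k\beta^{i-1}$, so $1\leq|x_i-x_i'|\leq 4k$.

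For given $x$ and $i$, this leaves at most $8k$ choices of $x'_i$. By \eqref{entropy} there are at most $\beta^{i-1}$ choices of $(x'_1,\ldots,x'_{i-1})$. For each such $x'$, once $a_1,\ldots,a_{i-1}$ are known, at most one value of $a_i$ makes the two sums equal, so equality has probability at most $\beta^{1-i}$. Thus $\E(Z)\leq(1+8k^2)|\mathcal{X}|$. The Cauchy--Schwarz inequality gives $|\Sigma_j|^{-1}\leq Z/|\mathcal{X}|^2$, and the lemma follows.
\end{proof}

\section{Covering (Step III)}
For the first space, the work is already done.

\begin{prop}\label{seed}
For every large $g$ there is a set of at most $K$ positive integers, with $K$ as in \eqref{defK}, such that every $n\in[m_0,m_1]$ is a sum of $g$ distinct elements of the set.
\end{prop}
\begin{proof}
By Janson's inequality and Lemma \ref{fund1}, the probability that some $n\in[m_0,m_1]$ has no such representation in $\omega$ is at most $m_1e^{1-M/2}=eg^{-g}$. Combine this with \eqref{size}.
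\end{proof}

The rest of this section concerns the second space.

\subsection{Lemmas}
For a non-empty set $S\subseteq\Z$ and a positive integer $P$, let $\delta(S,P)$ be the proportion of residue classes modulo $P$ that do not meet $S$. Define
\[ \Phi(S,P):=\frac{1}{\log(1/\delta(S,P))}, \]
with $\Phi=0$ when $\delta=0$. This quantity measures progress both when $S$ meets few classes and when it misses few. Note that $\Phi\leq 1/(1-\delta)$.

Let $0<\eta\leq 1/10$. We call a random integer \emph{$\eta$-uniform modulo $P$} if it falls in each class with probability between $(1-\eta)/P$ and $(1+\eta)/P$. A uniformly chosen element of an interval containing at least $P/\eta$ integers has this property.

\begin{lem}\label{unif}
If $b$ is $\eta$-uniform modulo $P$, then the class of $b$ misses $S$ with probability at most $\delta(S,P)^{1-2\eta}$.
\end{lem}
\begin{proof}
Write $\delta=\delta(S,P)$ and $\sigma=1-\delta$. If $\delta\leq 1/2$, the probability is at most $(1+\eta)\delta\leq 2^{2\eta}\delta\leq\delta^{1-2\eta}$. If $\delta>1/2$, it is at most
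\[ 1-(1-\eta)\sigma=\delta+\eta\sigma\leq\delta e^{2\eta\sigma}\leq\delta^{1-2\eta}. \qedhere \]
\end{proof}

\begin{lem}\label{transl}
There is an absolute constant $c>0$, independent of $\eta\in(0,1/10]$, with the following property. If $w\geq 1$ and $b_1,\ldots,b_w$ are independent and $\eta$-uniform modulo $P$, then for every non-empty $S\subseteq\Z$,
\[ \E\,\Phi(S+\{0,b_1,\ldots,b_w\},P)\leq(w+1)^{-c}\,\Phi(S,P). \]
\end{lem}
\begin{proof}
We may assume that $\delta(S,P)=e^{-u}$ with $0<u<\infty$. Put $\sigma=1-e^{-u}$, $b_0=0$, $S^+=S+\{b_0,\ldots,b_w\}$ and $V=\Phi(S^+,P)/\Phi(S,P)$. Then $0\leq V\leq1$. We prove two estimates for $V$.

First suppose $u\leq 1/10$, so that $0.95u\leq\sigma\leq u$, and let $1\leq v\leq w$. For $l<l'$, the expected proportion of classes meeting both $S+b_l$ and $S+b_{l'}$ is at most $(1+\eta)\sigma^2$. By Markov's inequality, the sum of these proportions over $0\leq l<l'\leq v$ exceeds $(v+1)\sigma/4$ with probability at most $3vu$. When it does not, inclusion--exclusion shows that $S^+$ meets a proportion at least $\frac34(v+1)\sigma\geq 0.7(v+1)u$ of the classes. Hence
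\begin{equation}\label{smallu}
 \E(V)\leq\frac{1}{0.7(v+1)}+3vu\qquad(u\leq 1/10).
\end{equation}

Now let $u$ be arbitrary. A class $a$ missed by $S$ is also missed by $S^+$ only if $S$ misses the classes $a-b_1,\ldots,a-b_w$. By Lemma \ref{unif} and independence, $\E\,\delta(S^+,P)\leq e^{-(1+0.8w)u}$. Markov's inequality gives
\begin{equation}\label{largeu}
 \Pr\Big(V>\frac{1}{1+0.4w}\Big)\leq e^{-0.4wu}.
\end{equation}

Use \eqref{smallu} with $v=1$ if $u\leq 1/30$, and \eqref{largeu} otherwise. This shows that $\E(V)\leq 1-c_0$ for an absolute $c_0>0$. For $w\geq100$, use \eqref{smallu} with $v=\lfloor w^{1/4}\rfloor$ if $u\leq w^{-1/2}$, and \eqref{largeu} otherwise. This shows that $\E(V)\ll w^{-1/4}$. The two bounds together prove the lemma.
\end{proof}

\subsection{Covering at every scale}

\begin{prop}\label{geom}
There is an absolute constant $C_1$ such that, in $\mathcal{G}_{\lambda,k}$, the following holds with probability $1-O(k^{-3})$. Every positive integer $n\leq 140\beta^k$ is a sum of at most
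\[ \lambda k+\frac{C_1\log k}{\log(1+1/\lambda)} \]
terms from $a_1,\ldots,a_k$, with repetitions allowed.
\end{prop}
\begin{proof}
Let $c$ be as in Lemma \ref{transl}, and fix an absolute $\eta\in(0,1/10]$ with $(1-2\eta)^{-1}\leq 2^{c/2}$. Let $w$ and $r$ be the least positive integers with $\beta^w\geq4/\eta$ and $\beta^r\geq k$. Put
\[ d:=2w-1,\quad X:=\lceil16\beta^d\rceil,\quad T:=\Big\lceil\frac{24\log k}{c\log(w+1)}\Big\rceil,\quad i_*:=1+r+Td. \]
The minimality of $w$ gives $\beta\leq\beta^d\leq(4/\eta)^2\beta$, so $X\ll\beta$. Moreover
\[ \frac{1}{\log\beta}\leq w\ll 1+\frac{1}{\log(1+\lambda)}\ll k^{99/100}. \]
Thus $r/d\leq1+\log k$ and $T\ll\log k$, and so $i_*\leq k$ for large $k$.

For $\lambda\leq1$ we have $\log\beta\ll\lambda^{1/2}$, whence $w\gg\lambda^{-1/2}$. It follows that $\log(w+1)\gg\log(2+1/\lambda)$ for all $\lambda$. Since $\log(2+1/\lambda)\ll\log k$, we obtain
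\begin{equation}\label{extra}
 \beta T\ll\frac{(1+\lambda)\log k}{\log(2+1/\lambda)}\ll\frac{\log k}{\log(1+1/\lambda)}.
\end{equation}
It therefore suffices to use $\lambda k+O(\beta T)$ terms. The argument has three parts.
\medskip

\noindent$\bullet$ \textbf{Part 1:} \textit{Almost all classes modulo $a_i$.}

Fix $i\in[i_*,k]$, and put $j=i-r-Td\geq 1$. For $0\leq t\leq T$ let $i_t=j+r+td$ and $P_t=a_{i_t}$, so that $P_T=a_i$. Starting from $S_0:=\Sigma_j$, define for $0\leq t<T$
\begin{align*}
 S_t^+&:=S_t+\{0,a_{i_t+w},a_{i_t+w+1},\ldots,a_{i_t+d}\},\\
 S_{t+1}&:=S_t^++\{0,P_t,2P_t,\ldots,XP_t\}.
\end{align*}
The pair $(S_t,P_t)$ depends only on $a_1,\ldots,a_{i_t}$. By \eqref{asize}, the $w$ indices $l\in[i_t+w,i_t+d]$ satisfy
\begin{equation}\label{ratio}
 P_t/\eta\leq A_l\leq a_l\leq XP_t/4.
\end{equation}
This applies in particular to $a_l=P_{t+1}$.

We first bound the sizes of the elements. We have
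\[ \max S_0\leq4\lambda k\beta^{j-1}\leq4\lambda P_0\leq XP_0/2. \]
If $\max S_t\leq XP_t/2$, then \eqref{ratio} gives
\begin{equation}\label{maxS}
 \max S_t^+\leq\tfrac34XP_t,\qquad \max S_{t+1}\leq2XP_t\leq XP_{t+1}/2.
\end{equation}
By induction, \eqref{maxS} holds for all $t<T$.

Let $I$ be the interval of $P_{t+1}$ consecutive integers beginning at $\max S_t^+$. By \eqref{ratio} and \eqref{maxS}, it lies in $[0,XP_t]$. Hence every element of $I$ that is congruent modulo $P_t$ to an element of $S_t^+$ belongs to $S_{t+1}$. Now $I$ is a complete residue system modulo $P_{t+1}$, and a uniform element of $I$ is $\eta$-uniform modulo $P_t$. Lemma \ref{unif} thus shows that, for every outcome of the $a_l$,
\[ \delta(S_{t+1},P_{t+1})\leq\delta(S_t^+,P_t)^{1-2\eta}. \]
Consequently $\Phi(S_{t+1},P_{t+1})\leq2^{c/2}\Phi(S_t^+,P_t)$.

Conditionally on $a_1,\ldots,a_{i_t}$, the $w$ random integers used to form $S_t^+$ are independent, and they are $\eta$-uniform modulo $P_t$ by \eqref{ratio}. Lemma \ref{transl} now gives
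\begin{equation}\label{decay}
 \E\,\Phi(S_{t+1},P_{t+1})\leq(w+1)^{-c/2}\,\E\,\Phi(S_t,P_t).
\end{equation}

To start the iteration, note that $S_0\subseteq[0,4k\beta^j]$, and that $P_0\leq4k\beta^j$ by the minimality of $r$. A class modulo $P_0$ therefore contains at most $8k\beta^j/P_0$ elements of $S_0$, so $\Phi(S_0,P_0)\leq8k\beta^j/|\Sigma_j|$. By Lemma \ref{fund2}, this has expectation $O(k^6)$. From \eqref{decay} and the choice of $T$ we get $\E\,\Phi(S_T,a_i)\ll k^{-6}$. By Markov's inequality and a union bound, with probability $1-O(k^{-3})$ we have
\begin{equation}\label{almost}
 \delta(S_T,a_i)\leq e^{-k^2}\qquad\text{for every } i\in[i_*,k],
\end{equation}
where $S_T$ is the set constructed for that $i$. Assume \eqref{almost} from now on.
\medskip

\noindent$\bullet$ \textbf{Part 2:} \textit{All integers between $140\beta^{i-1}$ and $140\beta^{i}$.}

Fix $i\in[i_*,k]$ again. Each element of $S_T$ is a sum of at most
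\[ D:=\lambda k+T(X+1)\leq2\beta k \]
terms from $a_1,\ldots,a_i$. Put $f=\lfloor\beta/k\rfloor$ and
\[ H:=\Big\{\sum_{l<i}x_la_l:\ x_l\in\{0,1,\ldots,f\}\Big\}. \]
Any coefficient in $[0,D]$ can be written as $(f+1)z+x$ with $0\leq x\leq f$ and $0\leq z<2k^2$. Hence, modulo $a_i$, the set $S_T$ is covered by at most $(2k^2)^k$ translates of $H$. As $S_T$ meets at least half of the classes, $H$ meets a proportion at least $\frac12(2k^2)^{-k}>e^{-k^2}$ of them. By \eqref{almost}, for every integer $n$ the sets $n-H$ and $S_T$ meet a common class. Thus $S_T+H$ meets every class modulo $a_i$.

By \eqref{asize}, \eqref{maxS} and $X\leq17\beta^d$,
\[ \max(S_T+H)\leq2X\cdot4\beta^{i-d-1}+kf\cdot4\beta^{i-2}\leq140\beta^{i-1}. \]
Every integer $n$ with $140\beta^{i-1}\leq n\leq140\beta^i$ is therefore of the form $s+xa_i$, where $s\in S_T+H$ and $0\leq x\leq140\beta$. The number of terms used is at most $D+kf+140\beta=\lambda k+O(\beta T)$.
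\medskip

\noindent$\bullet$ \textbf{Part 3:} \textit{The integers below $140\beta^{i_*-1}$.}

Let $L=\lceil(i_*-1)/d\rceil\ll\log k$. Such an integer is at most $140\beta^{Ld}$. Expand it greedily in terms of $a_{1+(L-1)d},\ldots,a_{1+d},a_1$, recalling that $a_1=1$. By \eqref{asize}, no coefficient exceeds $140\beta^d$. The number of terms is thus $O((1+\lambda)\log k)$. This is at most $\lambda k$, because $\lambda\geq k^{-99/100}$ and $k$ is large.
\end{proof}

\section{Lifting (Step IV)}

\subsection{The lifting lemma}
Subgroups of $\R/\Z$ of pairwise coprime orders have direct sum equal to a cyclic group, whichever of them we select. We attach one such subgroup to each element of a given basis. A single additional summand then absorbs all carries and rounding errors.

\begin{lem}\label{lift}
Let $h=g+1$, and let $s_1,\ldots,s_L\in\N$ be such that every integer in $[m_0,m_1]$ equals $\sum_{u\in U}s_u$ for some $U\subseteq\{1,\ldots,L\}$ with $|U|=g$. Let $q$ be a positive integer, and let $q_0,q_1,\ldots,q_L$ be pairwise coprime positive integers with $q_1,\ldots,q_L\geq q$. Put $N=q_0q^g$. Then there is $\A\subseteq\N$ with
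\[ |\A|\leq h(h+1)q_0+q_1+\cdots+q_L \]
such that every integer in $[(m_0+g)N,m_1N]$ is a sum of $h$ elements of $\A$.
\end{lem}
\begin{proof}
Let $\A$ be the union of the sets
\begin{align*}
 \A_0&:=\{\lfloor Nx/q_0\rfloor+j:\ 0\leq x<hq_0,\ 0\leq j\leq h\},\\
 \A_u&:=\{Ns_u+\lfloor Nx/q_u\rfloor:\ 0\leq x<q_u\}\qquad(1\leq u\leq L),
\end{align*}
where $x$ and $j$ run over integers. Given $n$ in the stated range, choose $U$ with $|U|=g$ and $\sum_{u\in U}s_u=\lfloor n/N\rfloor-g$. Then
\[ \nu:=n-N\sum_{u\in U}s_u\quad\text{satisfies}\quad gN\leq\nu<hN. \]
Put $Q=q_0\prod_{u\in U}q_u\geq N$ and $z=\lfloor\nu Q/N\rfloor$. We have
\begin{equation}\label{approx}
 g\leq z/Q<h,\qquad 0\leq\nu-Nz/Q<1.
\end{equation}

For each $u\in U$, choose $0\leq x_u<q_u$ with $x_uQ/q_u\equiv z\pmod{q_u}$. Then $z-\sum_{u\in U}x_uQ/q_u$ is divisible by every $q_u$ with $u\in U$, and hence by $Q/q_0$. So there is an integer $x_0$ with
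\[ \frac zQ=\frac{x_0}{q_0}+\sum_{u\in U}\frac{x_u}{q_u}. \]
The sum over $U$ is non-negative and less than $g$, so $0\leq x_0<hq_0$ by \eqref{approx}. Finally, the integer
\[ j:=\nu-\sum_{u\in U\cup\{0\}}\lfloor Nx_u/q_u\rfloor \]
is the sum of $\nu-Nz/Q$ and $h$ fractional parts, so $0\leq j\leq h$. This expresses $n$ as the sum of one element from each $\A_u$ with $u\in U\cup\{0\}$.
\end{proof}

\subsection{Proof of the Main Theorem}
Write $m=\min\{h,k\}$. Since $\binom{h+k}{h}\leq(2e\max\{h,k\}/m)^m$, the bounds \eqref{digits} give
\[ n(h,k)\geq\frac12(2e)^{-m}\binom{h+k}{h}. \]
As $m\geq2$, this proves both assertions when $m$ is bounded, provided $C$ is large enough. We may therefore assume that $h$ and $k$ are large.
\medskip

\noindent$\bullet$ \textbf{Case 1:} $k\geq h^{50}$.

Let $g=h-1$, and let $s_1,\ldots,s_L$, with $L\leq K$, be given by Proposition \ref{seed}. Put $q=\lfloor(1-3/h)k/K\rfloor$. By \eqref{Kbounds},
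\[ q\geq(1-4/h)k/K\geq h^{38}. \]
In particular $q^{2/3}\leq q/h$ and $q^{1/2}\geq K$, so Ingham's theorem provides distinct odd primes $q_1,\ldots,q_L$ between $q$ and $(1+1/h)q$. Let $q_0$ be the power of $2$ with $k/(4h^3)<q_0\leq k/(2h^3)$. The set $\A$ of Lemma \ref{lift} then satisfies
\[ |\A|\leq k/h+(1+1/h)(1-3/h)k\leq k-k/h. \]

We still have to represent the integers below $(m_0+g)N$. By \eqref{Kbounds}, for large $h$,
\[ (m_0+g)N\leq2m_0\,k\,\frac{k^g}{K^g}\leq\frac{k^h}{g^{2g}\,g!}\leq\Big(\frac{k}{h^2}\Big)^h. \]
So it is enough to adjoin the numbers $xb^i$ with $1\leq x<b$ and $0\leq i<h$, where $b=\lfloor k/h^2\rfloor+1$. There are at most $k/h$ of these. After discarding $0$, we have an $h$-basis for $m_1N$ with at most $k$ elements. Using \eqref{Kbounds} once more,
\[ n(h,k)\geq m_1q_0q^g\gg\frac{k}{h^3}\cdot\frac{m_1k^g}{K^g}\gg\frac{k^h}{h^3\,g!\,M}\gg\frac{k^h}{h!\,h^3\log h}. \]
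Since $k\geq h^2$, we have $\binom{h+k}{h}\leq(k+h)^h/h!\leq ek^h/h!$. Both assertions follow in this case.
\medskip

\noindent$\bullet$ \textbf{Case 2:} $k<h^{50}$.

Put $\lambda_0=h/k$ and, with $C_1$ as in Proposition \ref{geom},
\[ E:=\frac{C_1\log k}{\log(1+1/\lambda_0)},\qquad\lambda:=\frac{h-E}{k}. \]
As $h>k^{1/50}$ and $k$ is large, $E\leq C_1(1+h/k)\log k\leq h/2$. Thus $\lambda_0/2\leq\lambda\leq\lambda_0$, and in particular $\lambda\geq k^{-99/100}$. Moreover,
\[ \lambda k+\frac{C_1\log k}{\log(1+1/\lambda)}\leq\lambda k+E=h. \]
Proposition \ref{geom} therefore gives $n(h,k)\geq\beta(\lambda)^k$.

Between $\lambda$ and $\lambda_0$, the derivative of $\log\beta$ is at most $\log(1+2/\lambda_0)\leq2\log(1+1/\lambda_0)$. Hence
\[ k\log\beta(\lambda_0)-k\log\beta(\lambda)\leq2E\log(1+1/\lambda_0)=2C_1\log k. \]
By \eqref{entropy}, we conclude that
\[ n(h,k)\geq k^{-2C_1}\beta(\lambda_0)^k\geq k^{-2C_1}\binom{h+k}{h}. \]
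In the present case $k\leq m^{50}$, so the proof is complete. \qed

\section{Further remarks}

\begin{rem}[Cyclic groups]
An $h$-basis for $n$ remains a basis modulo every $n'\leq n+1$. So for every positive integer $n'\leq\binom{h+k}{h}/\min\{h,k\}^C$ there is a circulant digraph on $n'$ vertices with out-degree at most $k$ and diameter at most $h$. No Cayley digraph of an abelian group with these parameters has more than $\binom{h+k}{h}$ vertices. For fixed $k$, this extremal problem is governed by lattice coverings (cf.\ Dougherty \& Faber \cite{doufab04}), where a subexponential loss is available from Rogers \cite{rog59}. For fixed $h$, the product constructions of Bevan, Erskine and Lewis \cite{bel17} give about $(\theta k/h)^h$ vertices with $\theta<1.3$. The Main Theorem shows that the optimal $\theta$ tends to $e$ as $h\to\infty$.
\end{rem}

\begin{rem}
In Case 1, randomness is used only to find a subset of $[1,h^{10h}]$ that does not depend on $k$. Once this set is known, the bases for all $k\geq h^{50}$ are given explicitly by Lemma \ref{lift}.
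\end{rem}

\begin{rem}
We have not tried to optimize $C$, and the theorem says nothing new about the exact constants for small parameters such as $h=2$. We do not know whether the ratio $\binom{h+k}{h}/n(h,k)$ is unbounded.
\end{rem}

\begin{thebibliography}{99}

\bibitem{alon16}
N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{altbar80}
R.~Alter and J.~A. Barnett, \emph{A postage stamp problem}, Amer. Math. Monthly \textbf{87} (1980), 206--210.

\bibitem{bel17}
D.~Bevan, G.~Erskine, and R.~Lewis, \emph{Large circulant graphs of fixed diameter and arbitrary degree}, Ars Math. Contemp. \textbf{13} (2017), 275--291.

\bibitem{dav90}
A.~A. Davydov, \emph{Construction of linear covering codes}, Problems Inform. Transmission \textbf{26} (1990), 317--331.

\bibitem{doufab04}
R.~Dougherty and V.~Faber, \emph{The degree-diameter problem for several varieties of Cayley graphs I: the abelian case}, SIAM J. Discrete Math. \textbf{17} (2004), 478--519.

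\bibitem{dvomot47}
A.~Dvoretzky and Th.~Motzkin, \emph{A problem of arrangements}, Duke Math. J. \textbf{14} (1947), 305--313.

\bibitem{erdren65}
P.~Erd\H{o}s and A.~R\'enyi, \emph{Probabilistic methods in group theory}, J. Analyse Math. \textbf{14} (1965), 127--138.

\bibitem{erdtet90}
P.~Erd\H{o}s and P.~Tetali, \emph{Representations of integers as the sum of $k$ terms}, Random Structures Algorithms \textbf{1} (1990), 245--261.

\bibitem{guy04}
R.~K. Guy, \emph{Unsolved problems in number theory}, 3rd ed., Springer, 2004.

\bibitem{ing37}
A.~E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. Oxford \textbf{8} (1937), 255--266.

\bibitem{mro74}
A.~Mrose, \emph{Ein rekursives Konstruktionsverfahren f\"ur Abschnittsbasen}, J. reine angew. Math. \textbf{271} (1974), 214--217.

\bibitem{mro79}
A.~Mrose, \emph{Untere Schranken f\"ur die Reichweiten von Extremalbasen fester Ordnung}, Abh. Math. Sem. Univ. Hamburg \textbf{48} (1979), 118--124.

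\bibitem{nat26}
M.~B. Nathanson, \emph{Problems in additive number theory, VII: The structure of additive $h$-bases for $n$}, preprint (2026), arXiv:2605.26425.

\bibitem{pss06}
Y.~Peres, K.~Simon, and B.~Solomyak, \emph{Absolute continuity for random iterated function systems with overlaps}, J. London Math. Soc. \textbf{74} (2006), 739--756.

\bibitem{rod90}
{\O}.~J. R{\o}dseth, \emph{An upper bound for the $h$-range of the postage stamp problem}, Acta Arith. \textbf{54} (1990), 301--306.

\bibitem{rog59}
C.~A. Rogers, \emph{Lattice coverings of space}, Mathematika \textbf{6} (1959), 33--39.

\bibitem{roh37}
H.~Rohrbach, \emph{Ein Beitrag zur additiven Zahlentheorie}, Math. Z. \textbf{42} (1937), 1--30.

\bibitem{stoh55}
A.~St\"ohr, \emph{Gel\"oste und ungel\"oste Fragen \"uber Basen der nat\"urlichen Zahlenreihe I}, J. reine angew. Math. \textbf{194} (1955), 40--65.

\bibitem{taf19}
C.~T\'afula, \emph{An extension of the Erd\H{o}s--Tetali theorem}, Random Structures Algorithms \textbf{55} (2019), 173--214.

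\bibitem{win76}
R.~Windecker, \emph{Eine Abschnittsbasis dritter Ordnung}, Norske Vid. Selsk. Skr. \textbf{9} (1976), 1--3.

\end{thebibliography}
\end{document}
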